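# Massive spin-1/2 XXZ quantum chains by the zeros of the transfer matrices: String hypothesis and completeness of the Bethe–Takahashi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin-1/2 XXZ chain with $\Delta>1$ on $N$ sites, with antiperiodic or twisted periodic boundary conditions. The inhomogeneities are arbitrary real numbers, so the homogeneous chain is included. We prove the following.

**I)** For both boundary conditions, the zeros of every transfer matrix eigenvalue follow the string pattern up to the first fusion level with fewer than a fixed number of holes. For all but an exponentially small fraction of the eigenvalues, this locates all but an arbitrarily small fraction of the zeros.

**II)** In the periodic case, Bethe's string hypothesis holds for every eigenvalue in every sector where $|S^z|$ exceeds a constant independent of $N$. The string deviations are exponentially small in $|S^z|$.

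**III)** For $|S^z|\ge C\log N$, the string centres satisfy the Bethe–Takahashi equations with exponentially small errors, and Takahashi's quantum numbers are in one-to-one correspondence with the eigenvectors. These sectors contain all but a fraction $O(\log N/\sqrt N)$ of the states.

**Contents.** 1 Introduction. 2 The six-vertex chain in the massive regime. 3 Zeros of the transfer matrix eigenvalues. 4 Bethe roots. 5 Bethe–Takahashi equations and completeness. 6 Conclusion and outlook.

## 1 Introduction

An exact solution of a quantum chain can be used at large size only if one knows what the solutions of its spectral equations look like. Niccoli [1] used separation of variables (SOV) to characterize the whole spectrum of the antiperiodic XXZ chain by $N$ quadratic equations, and obtained determinant formulae for the form factors. He pointed out that these equations are not well suited to the continuum limit. He also expected the antiperiodic and periodic chains to have the same thermodynamic limit. Both issues require a description of the solutions for large $N$.

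For the periodic chain, the description in use since Bethe's paper of 1931 [2] is the *string hypothesis*. It makes three assertions:

- The Bethe roots are grouped in vertical, equally spaced strings centred on the real axis.
- The centres solve the real equations of Bethe, Takahashi and Gaudin [3, 4].
- The eigenvectors are labelled by the quantum numbers of these equations.

The thermodynamic Bethe ansatz rests on this hypothesis, and so does the numerical summation of form factor series [5].

The hypothesis is not true without restrictions. At $\Delta=1$ it fails already for two overturned spins [6]. At $\Delta>1$ and $S^z=0$, the analysis of the low-lying states in [7] finds complex roots that do not form strings. It has long been argued on physical grounds that a non-zero magnetization protects the strings [8].

Rigorous results cover finitely many magnons on the infinite line [9], two magnons on a finite ring [10], and real roots in and near the ground state [11]. The algebraic completeness theorems [12, 13] do not locate the roots. The counting arguments [2, 14] assume the hypothesis, and [15] concerns the limit $\Delta\to\infty$. To our knowledge, the hypothesis has not been proved for all eigenvectors of a sector with a finite density of overturned spins.

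Here we prove it for every $\Delta>1$ and all sufficiently large $|S^z|$ (Theorems 4.1, 5.1 and 5.2). We also prove a version that applies to the antiperiodic chain and to all sectors of the periodic one (Theorems 3.1 and 3.2).

### 1.1 Motivation for the use of the transfer matrix zeros

A direct analysis of the Bethe equations meets three difficulties:

i) The equations are singular on exact strings.

ii) Strings of different lengths can have the same centre.

iii) The equations give no a priori bound valid for all their solutions.

We work instead with the eigenvalues of the fused transfer matrices. Unitarity bounds them in a strip, so a large number of zeros makes them small inside that strip. The fusion relations then force the zeros at the neighbouring levels onto the real axis. Baxter's equation, read as a continued fraction, transfers this information to the Bethe roots.

The use of analyticity strips for the fusion hierarchy goes back to [16]. The identification of the zeros in these strips with holes is the idea behind string–charge duality [17], where it is derived from the string hypothesis. String patterns of transfer matrix zeros in the antiperiodic chain were studied numerically in [18]. In the present paper the location of the zeros is proved.

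## 2 The six-vertex chain in the massive regime

We fix $\eta_0>0$ and take $\Delta=\cosh\eta$ with $\eta\ge\eta_0$. The letters $c,C$ and the symbol $O(\cdot)$ denote positive constants and bounds that depend only on $\eta_0$. We write
$$f^{[k]}(z)=f(z+ik\eta/2),\qquad f^\pm=f^{[\pm1]},\qquad \mathbb S_y=\{|\operatorname{Im}z|\le y\}.$$
Zeros are counted modulo $\pi$ and with multiplicity.

### 2.1 Fused transfer matrices

Let $\xi_1,\dots,\xi_N\in\mathbb R$ and $\phi(z)=\prod_n\sin(z-\xi_n)$. Let $V_j$ be the unitary spin $j/2$ representation of $U_q(sl_2)$, with $q=e^{-\eta}$ and $[\mathsf S^+,\mathsf S^-]=\sinh(2\eta\mathsf S^z)/\sinh\eta$. On $V_j\otimes\mathbb C^2_n$ we set
$$L_n(z)=\begin{pmatrix}\sin(z+i\eta\mathsf S^z)&i\sinh\eta\,\mathsf S^-\\ i\sinh\eta\,\mathsf S^+&\sin(z-i\eta\mathsf S^z)\end{pmatrix}_n ,\tag{2.1}$$
$$\mathsf T_j(z)=\operatorname{tr}_{V_j}\big[K\,L_N(z-\xi_N)\cdots L_1(z-\xi_1)\big].\tag{2.2}$$
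In the *periodic* case $K=e^{2i\kappa\mathsf S^z}$, with any twist $\kappa\in\mathbb R$. In the *antiperiodic* case $K|m\rangle=i^j|-m\rangle$, and $\mathsf T_1$ is the transfer matrix of [1] up to normalization. For $\xi_n=0$, the logarithmic derivative of $\mathsf T_1$ at $i\eta/2$ gives, up to constants,
$$H=\sum_{n=1}^N\big(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\big)$$
with the corresponding boundary condition.

We use the standard facts of fusion [19, 20]. The operators $\mathsf T_j(z)$ commute, and $\mathsf T_j(z)^\dagger=\mathsf T_j(\bar z)$. On a joint eigenvector, their eigenvalues $T_j$ are real trigonometric polynomials of degree at most $N$, with $T_j(z+\pi)=\pm T_j(z)$. With $T_{-1}=0$, $T_0=\phi$ and $t=T_1$, they satisfy
$$t^{[j+1]}\,T_j=\phi^{[j+2]}\,T_{j-1}^-+\phi^{[j]}\,T_{j+1}^+,\tag{2.3}$$
$$T_j^+T_j^-=\phi^{[j+1]}\phi^{[-j-1]}+T_{j-1}T_{j+1}.\tag{2.4}$$
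The SOV equations of [1] are (2.4) for $j=1$ at the points $\xi_n$.

**Lemma 2.1.** *For real $x$, $|T_j(x\pm i\eta/2)|\le(j+1)\,|\phi^{[j+1]}(x)|$.*

*Proof.* We have $\sinh^2\eta\;\mathsf S^\mp\mathsf S^\pm=\sinh^2\frac{(j+1)\eta}2-\sinh^2\eta(\mathsf S^z\pm\frac12)$. Multiplying out (2.1) then gives
$$L(x+i\eta/2)\,L(x+i\eta/2)^\dagger=\big|\sin\big(x+i(j+1)\eta/2\big)\big|^2 .$$
So $\mathsf T_j(x+i\eta/2)$ has the form $|\phi^{[j+1]}(x)|$ times the partial trace over $V_j$ of a unitary operator. The lower line follows by complex conjugation. ∎

### 2.2 Baxter's equation

In the periodic case, consider the sector with $M$ overturned spins, and suppose that $d=N-2M=2S^z>0$. Negative $S^z$ is obtained by reversing the spins and $\kappa$. From (2.1),
$$\lim_{\operatorname{Im}z\to+\infty}t(z)/\phi(z)=e^{i\kappa+d\eta/2}+e^{-i\kappa-d\eta/2}.\tag{2.5}$$

**Lemma 2.2.** *For every eigenvalue in this sector there are Bethe roots $\lambda_1,\dots,\lambda_M\in\mathbb C$ such that*
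$$t\,Q=\phi^+Q^{[-2]}+\phi^-Q^{[2]},\qquad Q(z)=e^{-\kappa z/\eta}\prod_{a=1}^M\sin(z-\lambda_a).\tag{2.6}$$

*Proof.* For generic parameters the Bethe vectors form a basis of the sector [12], and (2.6) is the formula for their eigenvalues. Every eigenvalue is a limit of such eigenvalues. Normalizing the coefficients of $e^{\kappa z/\eta}Q$ and passing to a subsequence, we obtain a non-zero solution with frequencies among $-M,-M+2,\dots,M$.

Suppose this trigonometric polynomial behaves like $e^{-iM'z}$ as $\operatorname{Im}z\to+\infty$. Then (2.5) holds with $d$ replaced by $N-2M'\ge d$. Since $u+1/u$ is injective on $|u|>1$, we get $M'=M$. The same argument applies as $\operatorname{Im}z\to-\infty$. ∎

### 2.3 Normalized eigenvalues

Define $\Gamma_j(z)=\prod_n\gamma_j(z-\xi_n)$, where
$$\gamma_j(z)=\frac12\exp\Big(\frac{(j+1)\eta}2-\sum_{k\ge1}\frac{e^{-(j+1)k\eta}\cos2kz}{k\cosh k\eta}\Big).\tag{2.7}$$
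This function is holomorphic and non-zero for $|\operatorname{Im}z|<(j+2)\eta/2$. Comparing Fourier series, we find
$$\Gamma_j^+\Gamma_j^-=\phi^{[j+1]}\phi^{[-j-1]}\quad(j\ge0),\qquad \Gamma_{j-1}\Gamma_{j+1}=\Gamma_j^+\Gamma_j^-\quad(j\ge1).$$
Put $F_j=T_j/\Gamma_j$ and $Y_j=F_{j-1}F_{j+1}$, with $Y_0=0$. These functions are holomorphic for $|\operatorname{Im}z|<\eta$ and real on $\mathbb R$, and $Y_j$ is $\pi$-periodic. Relation (2.4) becomes
$$F_j^+F_j^-=1+Y_j .\tag{2.8}$$

For $j\ge1$, the function
$$h_j=\phi^{[j]}\Gamma_{j+1}^+/\Gamma_j=\phi^{[j+2]}\Gamma_{j-1}^-/\Gamma_j$$
is holomorphic and non-zero on $\mathbb S_{\eta/4}$. It satisfies $h_jh_{j+2}=\phi^{[j]}\phi^{[j+4]}$. Setting $G_j=t^{[j+1]}/h_j$, we rewrite (2.3) as
$$F_j\,G_j=F_{j-1}^-+F_{j+1}^+ .\tag{2.9}$$

## 3 Zeros of the transfer matrix eigenvalues

This section applies to any eigenvalue, for either boundary condition. We define:

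- $n_j$, the number of zeros of $F_j$ in $\mathbb S_{\eta/4}$, with $n_j=\infty$ if $F_j\equiv0$;
- $\nu_j=n_{j-1}+n_{j+1}$;
- $\tau_j=\max_{\mathbb S_{\eta/2}}|F_j|$.

Thus $n_0=N$, $\tau_0=1$, and $n_j\le N$ whenever $n_j$ is finite.

### 3.1 A priori bounds

The Green function of the cylinder $\mathbb S_{\eta/2}/\pi\mathbb Z$ is
$$\mathcal G(z,\theta)=\frac12\sum_{l\in\mathbb Z}\log\frac{\cosh X_l+\cos(u+u')}{\cosh X_l-\cos(u-u')},$$
where $X_l=\frac\pi\eta(\operatorname{Re}(z-\theta)+\pi l)$, $u=\frac\pi\eta\operatorname{Im}z$ and $u'=\frac\pi\eta\operatorname{Im}\theta$. Its mean over real $z$ is $\eta/2-|\operatorname{Im}\theta|$.

For $\theta\in\mathbb S_{\eta/4}$ and $y=\operatorname{Im}z$ we have
$$\mathcal G\ge c\,(\eta/2-|y|)\ \text{ on }\mathbb S_{\eta/2},\qquad c\le-\partial_y\mathcal G\le|\nabla\mathcal G|\le C\ \text{ for }|y-\eta/2|\le\eta/8.\tag{3.1}$$
Indeed, the $l$-th term is at least $c\cos u/\cosh X_l$. In the second region $u\pm u'\in[\pi/8,7\pi/8]$, so minus its $y$-derivative and the length of its gradient are both comparable to $1/(\eta\cosh X_l)$. Finally, $\sum_l1/\cosh X_l$ is comparable to $\eta$.

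The maximum principle now gives
$$|F_j(z)|\le\tau_j\,e^{-c\,n_j(\eta/2-|\operatorname{Im}z|)}\qquad(z\in\mathbb S_{\eta/2}).\tag{3.2}$$

**Lemma 3.1.** *For all $j\ge0$, $|\tau_{j+1}-\tau_j|\le1$.*

*Proof.* By (2.8), $\tau_j^2=\max_{\mathbb R}|1+Y_j|\le1+\tau_{j-1}\tau_{j+1}$. Suppose that $\tau_{j+1}-\tau_j=\delta>1$. Then $\tau_j>0$ and
$$\tau_{j+2}-\tau_{j+1}\ge\delta+(\delta^2-1)/\tau_j\ge\delta .$$
Iterating contradicts the bound $\tau_k\le k+1$ of Lemma 2.1. If instead $\tau_j-\tau_{j+1}>1$, the same computation run downwards gives $\tau_0-\tau_1>1$, which contradicts $\tau_0=1$. ∎

We fix a large constant $n_*=n_*(\eta_0)$, which will be increased finitely many times. A level $j\ge1$ is called *regular* if $\nu_j\ge n_*$. Level $0$ is regular by convention.

**Lemma 3.2.**

**I)** *If $|Y_j|\le1/2$ on $\mathbb S_{\eta/4}$, then $F_j$ has no zeros with $\eta/4\le|\operatorname{Im}z|\le3\eta/4$, and*
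$$\frac1\pi\int_0^\pi\log|F_j(x)|\,dx\ge-1-n_j\eta/2 .\tag{3.3}$$

**II)** *If $j\ge1$ is regular, then $\tau_j\le2$ and $|Y_j(z)|\le9e^{-c\nu_j(\eta/2-|\operatorname{Im}z|)}$ on $\mathbb S_{\eta/2}$. In particular I) applies.*

**III)** *If $j$ is regular, then on $\mathbb S_{5\eta/8}$ we have $F_j=B_je^{e_j}$ with*
$$\log|B_j|=-\sum_\theta\mathcal G(\cdot,\theta),\qquad |e_j|+|e_j'|\le C\max_{\mathbb S_{\eta/4}}|Y_j| .$$
*The sum runs over the $n_j$ zeros of $F_j$, and $e_j$ is real on $\mathbb R$.*

*Proof.* I) The first assertion follows from (2.8). Moreover $|F_j|^2\ge1/2$ on the boundary of $\mathbb S_{\eta/2}$, so (3.3) is Jensen's formula.

II) By (3.2) and Lemma 3.1, $\tau_j^2\le1+e^{-c\nu_j\eta/2}(\tau_j+1)^2$. For large $n_*$ this forces $\tau_j\le2$, hence $\tau_{j\pm1}\le3$. Now apply (3.2) to $F_{j\pm1}$.

III) Write $\log(1+Y_j)=\sum_ka_ke^{2ikz}$. Then $|a_k|\le Ce^{-|k|\eta/2}\max_{\mathbb S_{\eta/4}}|Y_j|$. The function
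$$e_j=\sum_k\frac{a_k\,e^{2ikz}}{2\cosh k\eta}$$
obeys the stated bound, and $e_j^++e_j^-=\log(1+Y_j)$. Hence $B_j=F_je^{-e_j}$ has modulus one on the boundary of $\mathbb S_{\eta/2}$. This gives the formula for $\log|B_j|$, which extends to $\mathbb S_{5\eta/8}$ by harmonic continuation. ∎

### 3.2 Holes and string centres

Put $\varepsilon_j=e^{-c_*\eta n_j}$. If $j$ is regular and $n_j\ge n_*$, then the levels $j\pm1$ are regular too. By (3.2) and Lemma 3.2, we can choose $c_*=c_*(\eta_0)>0$ so that in this situation
$$|F_j|\le2\varepsilon_j^4,\qquad|Y_{j\pm1}|\le9\varepsilon_j^4\qquad\text{on }\mathbb S_{\eta/4}.\tag{3.4}$$

**Proposition 3.1.** *Let $j\ge1$ be regular, with $n_j\ge n_*$. Then $M_j=\nu_j/2-n_j$ is a non-negative integer, and the following hold in $\mathbb S_{\eta/4}$.*

**I)** *The zeros of $F_j$ are real and simple.*

**II)** *$G_j$ has exactly $M_j$ zeros $w_{j\alpha}$. They are simple, and $|\operatorname{Im}w_{j\alpha}|\le\varepsilon_j/\nu_j$.*

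**III)** *Outside the open discs of radius $\varepsilon_j/\nu_j$ around the $w_{j\alpha}$, we have $|G_j|\ge1/\varepsilon_j$.*

We call the zeros of $F_j$ the *holes* of level $j$. We call the real numbers $x_{j\alpha}=\operatorname{Re}w_{j\alpha}$ the *centres* of level $j$.

*Proof.* By Lemma 3.2 and (2.8), the function
$$Z_j=\frac{F_{j+1}^+}{F_{j-1}^-}=\frac{Y_j^+}{1+Y_{j-1}}=\frac{1+Y_{j+1}}{Y_j^-}\tag{3.5}$$
is holomorphic, $\pi$-periodic and non-zero on $\mathbb S_{\eta/4}$. Call the zeros of $1+Z_j$ *vacancies*. By (2.9), they are the zeros of $F_j$ together with those of $G_j$.

By Lemma 3.2 II), $|Z_j|\le1/2$ for $-\eta/4\le\operatorname{Im}z\le-\eta/8$, and $|Z_j|\ge2$ for $\eta/8\le\operatorname{Im}z\le\eta/4$. So the vacancies lie in $\mathbb S_{\eta/8}$. There we put $\Phi_j=i\log Z_j$. It satisfies
$$c\nu_j\le\operatorname{Re}\Phi_j'\le|\Phi_j'|\le C\nu_j,\qquad\Phi_j(z+\pi)=\Phi_j(z)+\pi\nu_j,\qquad\operatorname{Im}\Phi_j\big|_{\mathbb R}=O(\varepsilon_j^4).\tag{3.6}$$
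For the first property, use the second form of (3.5), the identity $\operatorname{Re}(if'/f)=\partial_y\log|f|$, Lemma 3.2 III) and (3.1). The factor $1+Y_{j-1}$ contributes $O(\varepsilon_j^4)$ by Cauchy's estimate. The second property is the argument principle for the real functions $F_{j\pm1}$. The third follows from $|Z_j|^2=(1+Y_{j+1})/(1+Y_{j-1})$ on $\mathbb R$.

Since the strip is convex, (3.6) gives
$$c\nu_j|z-w|\le|\Phi_j(z)-\Phi_j(w)|\le C\nu_j|z-w| .$$
On each vertical segment $\operatorname{Im}\Phi_j$ is increasing. It vanishes once, at distance $O(\varepsilon_j^4/\nu_j)$ from $\mathbb R$. Hence $\Phi_j$ takes every real value exactly once.

The vacancies are the solutions of $\Phi_j\in\pi+2\pi\mathbb Z$. There are therefore $\nu_j/2$ of them. They are simple, at least $c/\nu_j$ apart, and within $O(\varepsilon_j^4/\nu_j)$ of $\mathbb R$. If $\theta$ is a zero of $F_j$, then $\theta$ and $\bar\theta$ are both vacancies, so they coincide. This proves I) and II).

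By (2.8) and $\tau_{j\pm1}\le2$, we have $|F_{j-1}^-|\ge1/4$ for $\operatorname{Im}z\le0$, and $|F_{j+1}^+|\ge1/4$ for $\operatorname{Im}z\ge0$. Thus (2.9) gives
$$|F_jG_j|\ge\tfrac14|1+Z_j^{\pm1}|\ge c\min\big(1,\ \nu_j\operatorname{dist}(z,\text{vacancies})\big),$$
with the exponent $+1$ in the lower half of the strip and $-1$ in the upper half. Together with (3.4), this yields $|G_j|\ge1/\varepsilon_j$ outside the discs of radius $\varepsilon_j/\nu_j$ around all the vacancies. These discs are disjoint. In a disc around a hole $G_j$ has no zero, so the bound holds there too, by the minimum principle. ∎

### 3.3 Results for both boundary conditions

Let
$$p(x)=x+\sum_{k\ge1}\frac{\sin2kx}{k\cosh k\eta},\qquad s(x)=\frac{p'(x)}{2\pi}=\sum_{l\in\mathbb Z}\frac1{2\eta\cosh\frac\pi\eta(x+\pi l)} .$$
Let $\mathcal H_j\subset\mathbb R$ be a set of representatives of the holes of level $j$, with $\mathcal H_0=\{\xi_n\}$ counted with multiplicity.

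**Theorem 3.1.** *Let $N\ge n_*$, and let $J\in[1,\infty]$ be the first level with $n_J<n_*$.*

**I)** *Proposition 3.1 applies to every level $1\le j<J$. The sequence $n_j$, $j\le J$, is convex and non-increasing.*

**II)** *If $J\ge2$, the zeros of $t$ in $\mathbb S_{(2J+1)\eta/4}$ are the $n_1$ real holes of level $1$ and the conjugate pairs*
$$x_{j\alpha}\pm i\Big(\frac{(j+1)\eta}2+\operatorname{Im}w_{j\alpha}\Big),\qquad1\le j<J,\quad1\le\alpha\le M_j .$$
*At most $N/J$ zeros of $t$ lie elsewhere.*

**III)** *For $1\le j\le J-2$ there is $\sigma_j\in\{0,1\}$ such that the holes and the centres of level $j$ are in bijection with the solutions $x\in\mathbb R/\pi\mathbb Z$ of*
$$\sum_{\theta\in\mathcal H_{j-1}}p(x-\theta)+\sum_{\theta\in\mathcal H_{j+1}}p(x-\theta)\in\pi\sigma_j+2\pi\mathbb Z .\tag{3.7}$$
*Corresponding points are within $\varepsilon_j/\nu_j$ of each other.*

*Proof.* I) Every level $j\le J$ is regular, because $n_{j-1}\ge n_*$. Convexity is the statement $M_j\ge0$. If $J$ is finite, the last step of the sequence is a decrease, and hence all steps are. If $J=\infty$, the sequence is convex and bounded, hence non-increasing.

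II) The zeros of $t$ in $\mathbb S_{3\eta/4}$ are those of $F_1$. Its zeros within $\eta/4$ of the line $\operatorname{Im}z=(j+1)\eta/2$ are the shifted zeros of $G_j$. For finite $J$, we have found
$$n_1+2\sum_{j<J}M_j=N-(n_{J-1}-n_J)$$
zeros. By convexity, $n_{J-1}-n_J\le N/J$.

III) Let $\beta(z)=\sin z/\gamma_0(z)$. From (2.7), $\beta(x+i\eta/2)=ie^{-ip(x)}$ and $\beta^+\beta^-=1$. The holes of levels $j\pm1$ are real, so $B_{j\pm1}=\pm\prod_\theta\beta(\cdot-\theta)$. Hence $\Phi_j(x)$ equals the left side of (3.7), up to a constant in $\pi\mathbb Z$ and an error $O(\varepsilon_j^4)$. The claim follows from (3.6). ∎

The theorem says nothing when $J=1$, as happens for the antiferromagnetic ground state. The next result shows that small values of $J$ are exceptional.

**Theorem 3.2.** *Fix $\eta$ and an integer $L$. There is $b>0$ such that, for large $N$, all but a fraction $e^{-bN}$ of the $2^N$ eigenvalues satisfy $n_j\ge bN$ for every $j\le L$. In particular, they have $J>L$.*

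*Proof.* Let $b<1$ and $bN\ge n_*$. Suppose that $j\le L$ is the first level with $n_j<bN$. It is regular, so (3.3) gives
$$\frac1\pi\int_0^\pi|F_j|^2\,dx\ge e^{-2-b\eta N}.$$
It therefore suffices to bound the average of $|F_j(x)|^2$ over all eigenvalues by $(j+1)^2r^N$, with $r<1$, and then to choose $b$ small.

Let $L_{ab}(z)\in\operatorname{End}V_j$ be the four entries of (2.1). The matrix $E(z)=\sum_{a,b}L_{ab}L_{ab}^\dagger/(2|\gamma_j|^2)$ is diagonal, with entries
$$\frac{|\sin(z+i\eta m)|^2+|\sin(z-i\eta m)|^2+k_m}{2|\gamma_j(z)|^2},\qquad k_m\ge0\ \text{constant}.$$
These entries are subharmonic, $\pi$-periodic and even in $\operatorname{Im}z$. By the proof of Lemma 2.1, they equal $1$ on $\operatorname{Im}z=\eta/2$. They are not constant, since the holomorphic function $\sin(z+i\eta m)/\gamma_j(z)$ is not. Hence $E(x)\le r<1$ on $\mathbb R$.

Apply $|\operatorname{tr}X|^2\le(j+1)\operatorname{tr}XX^\dagger$ to each matrix element of (2.2), and sum over the spin indices one site at a time. This gives
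$$2^{-N}\operatorname{Tr}\,\mathsf T_j(x)\mathsf T_j(x)^\dagger\le(j+1)^2r^N\,\Gamma_j(x)^2 .\qquad∎$$

**Corollary 3.1.** *Take a sequence of eigenvalues with $N\to\infty$ and $J\to\infty$, at fixed $\eta$. Suppose that the measures $N^{-1}\sum_{\theta\in\mathcal H_j}\delta_\theta$ converge to $\rho_j^h$ on $\mathbb R/\pi\mathbb Z$ for all $j\ge0$. Then the measures $N^{-1}\sum_\alpha\delta_{x_{j\alpha}}$ converge to limits $\rho_j$. For both boundary conditions, the Gaudin–Takahashi equations hold:*
$$\rho_j+\rho_j^h=s*(\rho_{j-1}^h+\rho_{j+1}^h),\qquad j\ge1 .$$

*Proof.* By Theorem 3.1 III), the number of holes and centres in an interval is the increment of the left side of (3.7), divided by $2\pi$, up to $O(1)$. ∎

## 4 Bethe roots

From now on the boundary condition is periodic, with any twist, and $d=N-2M>0$.

**Theorem 4.1.** *There is $d_0=d_0(\eta_0)$ with the following property, for all $N$, $\xi$ and $\kappa$. If $d\ge d_0$, then every eigenvalue of the sector has $J=\infty$ and*
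$$M=\sum_jjM_j,\qquad n_j=N-2\sum_k\min(j,k)M_k\ge d .\tag{4.1}$$
*Its Bethe roots can be numbered so that, modulo $\pi$,*
$$\lambda_{j\alpha a}=x_{j\alpha}+\frac{i\eta}2(j+1-2a)+\delta_{j\alpha a},\qquad|\delta_{j\alpha a}|\le Ce^{-c_*\eta d},\tag{4.2}$$
*where $1\le\alpha\le M_j$ and $1\le a\le j$.*

*Proof.* **Step 1: high levels have many holes.** As $j\to\infty$, both $\Gamma_{j+1}^+/\Gamma_j$ and $\phi^{[j+1]}/\phi^{[j]}$ tend to $e^{N\eta/2}$. So $G_j$ tends to the constant (2.5), uniformly on $\mathbb R$. Put $\sigma=\sinh(d\eta/2)$. Then $|G_j|\ge\sigma$ on $\mathbb R$ for large $j$.

By (2.9) and Lemma 3.1, $|F_j|\le2(\tau_j+1)/\sigma$ on $\mathbb R$. Consequently $\tau_j^2\le1+4(\tau_j+2)^2/\sigma^2$. For large $d_0$ this forces $\tau_j\le2$, and so $|F_j|\le6/\sigma$ on $\mathbb R$.

The three lines theorem then gives $|Y_j|\le12/\sigma\le1/2$ on $\mathbb S_{\eta/4}$. Now (3.3) yields $n_j\ge d-C\ge n_*$ for all large $j$.

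**Step 2: all levels have many holes.** Suppose that some level has fewer than $n_*$ holes, and let $j_0$ be the last such level. All levels $j\ge j_0$ are regular, and Proposition 3.1 applies to all $j>j_0$. Thus $(n_j)_{j\ge j_0}$ is convex and bounded, hence non-increasing. This contradicts $n_{j_0}<n_*\le n_{j_0+1}$.

So $J=\infty$. The sequence $n_j$ is eventually equal to some $n_\infty\ge n_*$, and
$$n_{j-1}-n_j=2\sum_{k\ge j}M_k .\tag{4.3}$$

**Step 3: a continued fraction.** Let $\mathcal D$ be the union, over all levels, of the discs of Proposition 3.1 III). By (4.3), the numbers $n_j$ with $M_j>0$ are distinct integers. The sum of the diameters of the discs is therefore at most
$$\sum_{j:\,M_j>0}\varepsilon_j\le Ce^{-c_*\eta n_\infty}.\tag{4.4}$$
On $\mathbb S_{\eta/4}\setminus\mathcal D$ we have $|G_j|\ge2$ for every $j\ge1$. Define
$$R_j=\frac{\phi^{[j+2]}\,Q^{[j-1]}}{t^{[j+1]}\,Q^{[j+1]}} .$$
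Baxter's equation (2.6) and the identity $h_jh_{j+2}=\phi^{[j]}\phi^{[j+4]}$ give
$$R_j=1-\frac1{G_j\,G_{j+2}\,R_{j+2}} .$$
Since $Q$ has degree $M$, equation (2.6) also shows that $R_j\to(1+e^{-2i\kappa-d\eta})^{-1}$ as $j\to\infty$, uniformly on $\mathbb S_{\eta/4}$. Downward induction on $j$ now gives
$$|R_j-1|\le1/2\qquad\text{on }\mathbb S_{\eta/4}\setminus\mathcal D,\quad j\ge1.\tag{4.5}$$

**Step 4: counting the roots.** The ratio $Q^{[j-1]}/Q^{[j+1]}$ equals $R_jG_j$ times a holomorphic function without zeros on $\mathbb S_{\eta/4}$. For large $m$, $Q^{[m]}$ has no zeros in this strip. By (4.5), no $Q^{[m]}$ with $m\ge0$ vanishes on $\mathbb S_{\eta/4}\setminus\mathcal D$.

Let $\mathcal C$ be a connected component of $\mathcal D$. By (4.5), $R_j$ does not wind along $\partial\mathcal C$. So the number of zeros of $Q^{[j-1]}$ in $\mathcal C$ exceeds that of $Q^{[j+1]}$ by the number of points $w_{j\alpha}$ in $\mathcal C$. Summing over $j$, we find that $Q^{[m]}$ has one zero in $\mathcal C$ for each $w_{j\alpha}\in\mathcal C$ with $j\in\{m+1,m+3,\dots\}$, and no others.

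This describes all the roots with $\operatorname{Im}\lambda\ge-\eta/4$. The function $\overline{Q(\bar z)}$ also solves (2.6), so the same argument describes the roots in the lower half-plane. The roots thus have the form (4.2), with deviations bounded by a constant times (4.4).

In particular $M=\sum_jjM_j$. Summing (4.3) gives (4.1) and $n_\infty=d$. ∎

**Remark 1.** The proof allows strings of different lengths to share a centre. It also covers the singular solutions of the homogeneous chain, which contain the roots $\pm i\eta/2$.

## 5 Bethe–Takahashi equations and completeness

### 5.1 Preliminary definitions

Let $\vartheta_n$ be the continuous odd function on $\mathbb R$ defined by
$$\frac{\sin(x+in\eta/2)}{\sin(x-in\eta/2)}=-e^{-i\vartheta_n(x)} .$$
It satisfies $\vartheta_n(x+\pi)=\vartheta_n(x)+2\pi$, and $\vartheta_n(x)-2x\to0$ uniformly as $\eta\to\infty$. Following [3], we put
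$$\Theta_{jk}=(1-\delta_{jk})\vartheta_{|j-k|}+2\vartheta_{|j-k|+2}+\dots+2\vartheta_{j+k-2}+\vartheta_{j+k},$$
$$\zeta_j(x)=\sum_{n=1}^N\vartheta_j(x-\xi_n)-2j\kappa-\sum_{k,\beta}\Theta_{jk}(x-x_{k\beta}).$$
With $N_j=n_j+M_j$, we have $\zeta_j(x+\pi)=\zeta_j(x)+2\pi N_j$. The Bethe–Takahashi equations are $\zeta_j(x_{j\alpha})=2\pi I_{j\alpha}$.

Given a partition $M=\sum_jjM_j$, define $n_j$ by (4.1). We call the quantum numbers *admissible* if
$$I_{j\alpha}\in\mathbb Z+\tfrac12(N+M_j+1),\qquad I_{j\alpha}\not\equiv I_{j\beta}\pmod{N_j}\quad(\alpha\ne\beta).$$
Moving a centre by $\pi$ adds to the vector $I$ a column of the matrix
$$A_{j\alpha,k\beta}=N_j\delta_{jk}\delta_{\alpha\beta}+2\min(j,k)-\delta_{jk}.$$
This matrix is positive definite, because $N_j>M_j$ and $\min(j,k)$ is a positive kernel.

A *label* is a partition of $M$ together with admissible quantum numbers, taken modulo the columns of $A$ and modulo permutations of strings of equal length. The following count is known [15], and we include its short proof.

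**Lemma 5.1.** *The number of labels with a given partition is*
$$\frac Nd\prod_j\binom{n_j+M_j-1}{M_j}.\tag{5.1}$$
*The total number of labels is $\binom NM$.*

*Proof.* In this proof the indices run over the $\ell$ lengths with $M_j>0$. The columns $(j,\alpha)$ and $(j,\beta)$ of $A$ differ by $N_j$ times the difference of two basis vectors. Modulo these differences and permutations, the numbers $I_{j\alpha}$ of length $j$ are determined by their set of residues modulo $N_j$ and by their sum $u_j$.

For each of the $\binom{N_j}{M_j}$ sets of residues, $u_j$ runs through an arithmetic progression of step $N_j$. So the vectors $(u_j)$, counted with multiplicity, have density $\prod_jN_j^{-1}\binom{N_j}{M_j}$ in $\mathbb R^\ell$. The remaining identifications translate $(u_j)$ by the rows of
$$\mathcal B_{jk}=n_j\delta_{jk}+2\min(j,k)M_k .$$
The number of labels is therefore this density times $\det\mathcal B$.

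Every row of $\mathcal B$ sums to $N$. Subtract from each row the preceding one, and replace the last column by the sum of all columns. Expanding along that column leaves a triangular minor, and gives $\det\mathcal B=(N/d)\prod_jn_j$. This proves (5.1).

Bethe's identity [2, 14] states that, for $N'\ge2M$,
$$\sum_{\{M_j\}}\prod_j\binom{N'-2\sum_k\min(j,k)M_k+M_j}{M_j}=\binom{N'}M-\binom{N'}{M-1}.$$
For $N'=N-1$ the right side equals $\frac dN\binom NM$, which gives the total. ∎

### 5.2 Results

**Theorem 5.1.** *There is $D=D(\eta_0)$ such that, if $d\ge d_0$ and $\eta d\ge D\log N$, the centres of every eigenvalue of the sector satisfy*
$$\zeta_j(x_{j\alpha})=2\pi I_{j\alpha}+O(e^{-c_*\eta d/2})\tag{5.2}$$
*with admissible quantum numbers $I_{j\alpha}$.*

*Proof.* Let $X_k=T_k^+Q^{[k]}-T_{k-1}Q^{[k+2]}$. Then $X_0=\phi^+Q$. Eliminating $t$ between (2.3) and (2.6) gives $\phi^{[k+1]}X_{k+1}^+=\phi^{[k+3]}X_k$. By induction, $X_k=\phi^{[k+1]}Q^{[-k]}$. In normalized form this reads
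$$\frac{Q^{[-k]}}{Q^{[k]}}=\frac{T_k^+}{\phi^{[k+1]}}\Big(1-\frac{F_{k-1}}{F_k^+\,G_{k+1}\,R_{k+1}}\Big),\qquad F_{-1}=0.\tag{5.3}$$

Put $\varepsilon=e^{-c_*\eta d}$, and consider the two lines $\operatorname{Im}z=\pm\eta_0/(8N)$. For large $D$, $N^2\varepsilon^{1/2}$ is as small as we please, so these lines avoid $\mathcal D$. On them $|F_k^+|\ge c$. Indeed, $|F_k^+|^2\ge1/2$ on $\mathbb R$, and the logarithmic derivative of $F_k^+$ is $O(N)$ by (3.1) and Lemma 3.2 III).

By Proposition 3.1 III) and (4.5), the bracket in (5.3) is then $1+O(\varepsilon)$. Using (5.3) for $k=j\pm1$, we obtain on the two lines
$$\frac{\phi^{[j]}}{\phi^{[-j]}}\,\frac{Q^{[-j-1]}Q^{[1-j]}}{Q^{[j+1]}Q^{[j-1]}}=Y_j^+\,(1+O(\varepsilon))=Z_j\,(1+O(\varepsilon)).$$

On the left side, replace every root by its position in an exact string. By (4.2), each of the $4M$ sine factors changes by a factor $1+O(N\varepsilon)$. After cancellations, the left side becomes $(-1)^{N+M_j}e^{-i\zeta_j}$. This function is holomorphic and non-zero between the two lines, as is $Z_j$. The maximum principle therefore gives
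$$Z_j=(-1)^{N+M_j}e^{-i\zeta_j}\big(1+O(N^2\varepsilon)\big)$$
between the lines as well.

Thus $\zeta_j-\Phi_j$ equals a fixed element of $\pi(N+M_j)+2\pi\mathbb Z$, up to $O(N^2\varepsilon)$. The numbers $\Phi_j(w_{j\alpha})$ belong to $\pi+2\pi\mathbb Z$, and they are distinct modulo $\pi\nu_j=2\pi N_j$. By (3.6), $\Phi_j(x_{j\alpha})=\Phi_j(w_{j\alpha})+O(\varepsilon)$. This proves (5.2) and the admissibility. ∎

**Theorem 5.2.** *Under the hypotheses of Theorem 5.1, the spectrum of $\mathsf T_1(z)$ in the sector is simple. The map from eigenvalues to labels defined by (5.2) is a bijection.*

*Proof.* **Step 1: reduction to large $\eta$.** Let $m(\Lambda)$ be the total dimension of the eigenspaces with label $\Lambda$. The eigenvalues and their zeros depend continuously on $(\eta,\xi,\kappa)$, while the labels are discrete. So $m(\Lambda)$ is constant on the connected set of parameters allowed by the hypotheses.

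By Lemma 5.1, $\sum_\Lambda m(\Lambda)=\binom NM$ is the number of labels. It therefore suffices to show that $m(\Lambda)\le1$ for one choice of the parameters. We fix $N$, $M$ and a suitable $(\xi,\kappa)$, and let $\eta\to\infty$.

**Step 2: choice of $(\xi,\kappa)$.** In the limit, (5.2) becomes the linear system
$$(Ax)_{j\alpha}=\pi I_{j\alpha}+\sum_n\xi_n+j\kappa .$$
Let $x^\infty$ be its solution. Centres of equal length are distinct modulo $\pi$, since $x^\infty_{j\alpha}-x^\infty_{j\beta}=\pi(I_{j\alpha}-I_{j\beta})/N_j$. Moreover,
$$\partial_\kappa x^\infty_{j\alpha}=b_j:=\sum_{l=1}^j\frac d{n_{l-1}n_l}.$$
To check this, note that $n_jb_j+2\sum_k\min(j,k)M_kb_k$ vanishes at $j=0$, has zero second difference in $j$, and has slope $1$ for large $j$. It is therefore equal to $j$.

The velocities $b_j$ are positive and strictly increasing. So for almost every $(\xi,\kappa)$, and for every label, the centres $x^\infty_{j\alpha}$ are distinct from each other and from the $\xi_n$, modulo $\pi$.

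As $e^{i\kappa}\to\infty$, the operator $e^{-i\kappa}\mathsf T_1(z)$ tends to a diagonal entry of the monodromy matrix. That entry has simple spectrum for generic $\xi$ [1, Theorem 3.1]. So for a suitable $z$, the discriminant of $\mathsf T_1(z)$ on the sector is a non-zero analytic function of $(\eta,\xi,\kappa)$. We can thus also require the spectrum to be simple along a sequence $\eta\to\infty$.

**Step 3: uniqueness.** Take eigenvalues with label $\Lambda$ along this sequence, and write
$$\lambda_{j\alpha a}=y_{j\alpha a}+i\eta(j+1-2a)/2 .$$
By (4.2) and (5.2), we can choose representatives with $y_{j\alpha a}\to x^\infty_{j\alpha}$. By (2.6), each root satisfies
$$\phi^+(\lambda)\,Q(\lambda-i\eta)=-\phi^-(\lambda)\,Q(\lambda+i\eta).$$

Apart from the twist, each factor in this equation has the form $\sin(u+ik\eta/2)$. Here $k\in\mathbb Z$, and $u$ is a difference of two of the variables $y$, or of a $y$ and a $\xi_n$. Such a factor is $q^{-|k|/2}$ times a function of $(y,\sqrt q)$ that is holomorphic near $(x^\infty,0)$. By Step 2, this function is non-zero there, except for the factors
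$$v_a=\sin(y_{j\alpha a}-y_{j\alpha,a+1}),\qquad1\le a<j,$$
which join neighbours in one string.

Put $v_0=v_j=1$. The equation for the $a$-th root of a string expresses $v_a$ as $v_{a-1}$ times a power of $\sqrt q$ and a non-vanishing holomorphic function. Hence the equations for that string are equivalent to
$$v_a=q^{\mu_a}\,U_a(y,\sqrt q),\qquad1\le a\le j,\tag{5.4}$$
with $\mu_a\in\frac12\mathbb Z$ and $U_a$ holomorphic and non-zero. Our sequence of solutions has $v_a\to0$ for $a<j$, while $v_j=1$. Therefore $\mu_a>0$ for $a<j$, and $\mu_j=0$.

The last equation of (5.4) is the product of all the equations of the string. In this product the factors internal to the string cancel up to a sign. When all strings are exact, with centres $x$, it follows that $U_j=\pm e^{\pm i\zeta_j(x_{j\alpha})}$. At $q=0$ this is a constant times $e^{\pm2i(Ax)_{j\alpha}}$.

At $q=0$, the other equations say that the $y$'s of each string are equal. The Jacobian of the system (5.4) at $(x^\infty,0)$ is thus block triangular, and it is invertible because $A$ is. By the implicit function theorem, for small $q$ the system has only one solution near $x^\infty$.

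So for large $\eta$ in our sequence there is at most one $Q$, and hence at most one eigenvalue, with label $\Lambda$. That eigenvalue is simple, so $m(\Lambda)\le1$. ∎

**Corollary 5.1.** *For every $d\ge d_0$, the number of independent eigenvectors with $M_j$ strings of length $j$, $j\ge1$, is given by (5.1).*

*Proof.* The numbers $M_j$ are locally constant for $\eta\ge\eta_0$. For large $\eta$, Theorem 5.2 applies. ∎

## 6 Conclusion and outlook

### 6.1 Results

For the XXZ chain with $\Delta>1$, homogeneous or with real inhomogeneities, we have proved:

- The string pattern of the transfer matrix zeros, for both antiperiodic and periodic boundary conditions, with the same integral equations in the thermodynamic limit.
- The string form of all Bethe roots of all periodic eigenvectors with $2|S^z|\ge d_0$, and the exact number of eigenvectors with each string content.
- The Bethe–Takahashi equations and the completeness of their quantum numbers, when in addition $2\eta|S^z|\ge D\log N$.

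The sectors left out by the last statement contain a fraction $O(\log N/\sqrt N)$ of the states.

### 6.2 Comparison with other results

The theorems of [1, 12, 13] identify the spectrum with the solution set of an algebraic system. Theorems 4.1–5.2 say where those solutions lie and how they are labelled, with bounds uniform in $N$.

The limiting linear system of Section 5 is the string centre equation of Kuniba and Nakanishi [15], and the idea of expanding around $q=0$ is theirs. Here that expansion is used only for uniqueness. The estimates of Sections 3 and 4 carry the classification to every $\Delta>1$.

Our restrictions match the known failures of the hypothesis. In view of [6], the threshold $d_0$ must diverge as $\Delta\to1$. In view of [7], some lower bound on $|S^z|$ is needed.

### 6.3 Outlook

Three problems are left open. The regime $|\Delta|\le1$ is not treated. For the antiperiodic chain, and for bounded $|S^z|$, we have located the zeros of $t$ below level $J$, but not the Bethe roots. Finally, we have not taken the thermodynamic limit of the form factor determinants of [1]. The description of the eigenvalues obtained here is an input that such a calculation requires.
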